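\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
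\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Absolute values and parity of eigenvalues]{Absolute values and parity of eigenvalues\\ of self-maps on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a surjective self-morphism of an $n$-dimensional smooth projective variety $X$ in any characteristic.
Hu, for abelian varieties, and Xie, in general, identified the spectral radius of $f^*$ on $H^{2k}(X,\mathbf{Q}_\ell)$ with the $k$-th numerical dynamical degree.
We extend this from the largest eigenvalue to the whole spectrum.
Every eigenvalue $\alpha$ of $f^*$ on $H^i(X,\mathbf{Q}_\ell)$ satisfies $|\alpha|^2=\deg f\cdot\nu_1^{m_1}\cdots\nu_r^{m_r}$, where the $\nu_j$ are positive eigenvalues of $f^*$ on divisor classes and the $m_j$ are integers with $\sum m_j=i-n$ and $\sum|m_j|\le n$.
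Counted with multiplicity, these absolute values split into the patterns given by power maps on products of projective spaces.
Along the way we extend Hu's parity theorem to all correspondences of all smooth projective varieties: real eigenvalues in odd degree have even multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\bk$ is an algebraically closed field, $\ell$ is a prime invertible in $\bk$, and varieties are smooth, projective and connected.
We write $H^i(X)$ for \'etale cohomology with coefficients in $\bQ_\ell$.
A \emph{correspondence} of an $n$-dimensional variety $X$ is a cycle $\Gamma$ of codimension $n$ on $X\times X$ with rational coefficients.
The characteristic polynomial $P_i(\Gamma,t)$ of $\Gamma^*$ on $H^i(X)$ lies in $\bQ[t]$ by \cite{KM74}, and by eigenvalues we mean its complex roots.

\subsection{Parity of eigenvalues}

Over $\bC$, a correspondence preserves the Hodge decomposition, and complex conjugation exchanges the Hodge components of odd degree in pairs.
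Real eigenvalues in odd degree therefore have even multiplicity.
Hu \cite[Theorem~1.1]{Hu19} obtained the same conclusion for endomorphisms of abelian varieties in any characteristic, and raised the question for arbitrary varieties and correspondences.
The answer is affirmative.

\begin{theorem}\label{thm:parity}
Let $\Gamma$ be a correspondence of a variety $X$ over $\bk$, and let $i$ be odd.
Then each real root of $P_i(\Gamma,t)$ has even multiplicity.
Equivalently, $P_i(\Gamma,t)=P(t)\ol{P}(t)$ for some monic $P\in\bC[t]$.
\end{theorem}

\begin{remark}
This was known for the Frobenius endomorphism and for self-morphisms in degrees $1$ and $2n-1$ (see \cite[\S1.1]{Hu19}).
Polarized endomorphisms were treated in \cite{Hu25}.
Deligne observed that the general statement would follow from the standard conjectures \cite[Remark~1.3]{Hu19}.
\end{remark}

\subsection{Eigenvalues and dynamical degrees}

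Let $f$ be a surjective self-morphism of an $n$-dimensional variety $X$.
Denote by $\chi_i=\chi_i(f)$ the spectral radius of $f^*$ on $H^i(X)$.
Denote by $\lambda_k=\lambda_k(f)$ its spectral radius on the space $\N^k(X)_\bR$ of numerical classes of codimension $k$, so that $\lambda_0=1$ and $\lambda_n=\deg f$.
Truong \cite[Question~2]{Tru16} asked whether $\chi_{2k}=\lambda_k$, and posed the same question for the growth rates of rational maps.
The main theorem of \cite{Hu19} is this equality for abelian varieties.
Xie \cite{Xie24} proved it for all surjective self-morphisms, by showing that the cohomological and the numerical spectra have the same convex hull on a logarithmic scale.

The convex hull does not locate the eigenvalues in its interior.
Our main result describes these as well.
We record all absolute values in the multiset
\[
\Sp(f)\coloneqq\Big\{\Big(i-n,\ \frac{|\alpha|^2}{\deg f}\Big) : 0\le i\le 2n,\ \alpha\text{ is an eigenvalue of }f^*\text{ on }H^i(X)\Big\}.
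\]
For $\nu\in\bR_{>0}^r$ and $m\in\bZ^r$ put $\nu^m=\prod\nu_j^{m_j}$, and for $a\in\bZ_{\ge0}^r$ put $|a|=\sum a_j$.

\begin{definition}
Let $r\ge0$, $\nu\in\bR_{>0}^r$ and $a\in\bZ^r_{\ge0}$.
The \emph{box} of type $(\nu,a)$ is the multiset
\[
B(\nu,a)\coloneqq\Big\{\Big(\sum_jm_j,\ \nu^m\Big) : m_j\in\{-a_j,-a_j+2,\dots,a_j\}\text{ for all }j\Big\}.
\]
Its \emph{length} is $|a|$.
\end{definition}

For example, if $f$ raises the coordinates of the $j$-th factor of $\bP^{a_1}\times\dots\times\bP^{a_r}$ to the power $\nu_j$, then $\Sp(f)=B(\nu,a)$.

\begin{theorem}\label{thm:main}
Let $f$ be a surjective self-morphism of a variety $X$ of dimension $n$ over $\bk$.
Then $\Sp(f)$ is a disjoint union of boxes $B(\nu,a)$ with the following properties.
\begin{enumerate}[\rm(1)]
\item Every $\nu_j$ is a positive real eigenvalue of $f^*$ on $\N^1(X)_\bR$.
\item One box has length $n$ and all the others are shorter. For the longest box, the $\nu_j$, each repeated $a_j$ times, are the $n$ ratios $\lambda_k/\lambda_{k-1}$.
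\item For each box and each $e\in\bZ^r$ with $0\le e_j\le a_j$, one has $\lambda_n/\lambda_{n-|e|}\le\nu^e\le\lambda_{|e|}$.
\end{enumerate}
In particular, every eigenvalue $\alpha$ of $f^*$ on $H^i(X)$ satisfies
\[
|\alpha|^2=\deg f\cdot\nu_1^{m_1}\cdots\nu_r^{m_r},\qquad m_j\in\bZ,\quad\sum m_j=i-n,\quad\sum|m_j|\le n .
\]
\end{theorem}

The theorems of Hu and Xie are contained in the first part of the next corollary.
That part also replaces Dinh's inequality for Hodge components \cite[Proposition~5.8]{Dinh05} by one that makes sense in all characteristics.

\begin{corollary}\label{cor:main}
Keep the notation of Theorem~\ref{thm:main}.
\begin{enumerate}[\rm(1)]
\item An eigenvalue $\alpha$ on $H^i(X)$ that belongs to a box of length $n-c$ satisfies $|\alpha|^2\le\lambda_{(i-c)/2}\,\lambda_{(i+c)/2}$. In particular, $\chi_{2k}=\lambda_k$ for all $k$.
\item For $0<k<n$, at most one eigenvalue on $H^{2k}(X)$, counted with multiplicity, has absolute value greater than $\sqrt{\lambda_{k-1}\lambda_{k+1}}$.
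\end{enumerate}
\end{corollary}

\begin{remark}
Here are some special cases and related results.
\begin{enumerate}[(1)]
\item If $f$ is $q$-polarized, every $\nu_j$ equals $q$ and we get $|\alpha|^2=q^i$.
This is due to Serre \cite{Ser60} over $\bC$, to Deligne \cite{Del74} for the Frobenius, and to Xie \cite{Xie24} in general.
Our proof uses Deligne's results.

\item For a surface, the theorem says that all but at most two eigenvalues on $H^2(X)$ have absolute value $\sqrt{\deg f}$.
For automorphisms in positive characteristic this goes back to Esnault and Srinivas \cite{ES13}.

\item For a threefold, all but at most three eigenvalues $\alpha$ on $H^2(X)$ are such that $\deg f/|\alpha|^2$ is an eigenvalue on $\N^1(X)_\bR$.
Lo Bianco \cite{LB19} found relations of this kind for automorphisms of K\"ahler threefolds.
We have not found Theorem~\ref{thm:main} in the literature in general dimension, even over $\bC$.

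\item Over $\bC$, the case $k=1$ of Corollary~\ref{cor:main}(2) follows from \cite{Tru12} and Dinh's inequality.
The same threshold governs the degree asymptotics in \cite{Hu26}.

\item The $\nu_j$ cannot always be chosen among the ratios $\lambda_k/\lambda_{k-1}$.
Take a matrix in $\mathrm{SL}_3(\bZ)$ whose characteristic polynomial is irreducible with real roots $t_1,t_2,t_3$.
It acts on the blow-up at the origin of the cube of an elliptic curve, and the ratios are the $t_j^2$.
By Galois invariance, $\prod t_j^{2m_j}=1$ only if $m_1=m_2=m_3$.
But the exceptional divisor contributes the point $(-1,1)$ to $\Sp(f)$.
\end{enumerate}
\end{remark}

\begin{remark}
We comment on the method and its limits.
\begin{enumerate}[(1)]
\item The argument of \cite{Hu19} depends on the positivity of the Rosati involution.
Our substitute is Theorem~\ref{thm:pos}, a semidefinite Hodge--Riemann inequality which holds after a real specialization of certain $\ell$-adic numbers.
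It lets us transfer characteristic polynomials to a Hilbert space.
There we split off the nef eigenvectors of $f^*$ one at a time, using Schmid's theory of nilpotent orbits.

\item This method sees only traces.
It does not give the definiteness required by the standard conjecture of Hodge type, and it does not bound Jordan blocks.
Nor does it settle Truong's question for rational maps, which concerns norms of operators that are not powers of a single operator.
\end{enumerate}
\end{remark}

\section{Preliminaries on Lefschetz operators}\label{sec:prelim}

Given $X$ with a correspondence $\Gamma$ or a surjective self-morphism $f$, spread out these data, an ample divisor and a basis of $\N^1(X)_\bQ$ over a finitely generated $\bZ[1/\ell]$-algebra.
A general closed geometric fibre $X_0$ is a variety over some $\ol\bF_p$.
By smooth and proper base change it has the same cohomology ring and the same characteristic polynomials.
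Numerical and homological equivalence agree for divisors, so we obtain an injection
\begin{equation}\label{eq:spec}
\N^1(X)_\bR\hookrightarrow\N^1(X_0)_\bR .
\end{equation}
It commutes with $f^*$, and its image contains an ample class.
We therefore work over $\ol\bF_p$ until the proof of Theorem~\ref{thm:main}.

\begin{notation*}
We trivialize Tate twists. \emph{Algebraic} classes are rational combinations of cycle classes.
\begin{center}
\begin{tabular}{p{1.8cm}p{12.2cm}}
$H(X)$ & the ring $\bigoplus_iH^i(X)$ \\
$\pi_i$ & the projector of $H(X)$ onto $H^i(X)$ \\
$\pt$ & the class of a point \\
$\omega$ & a polarization, that is, a rational ample class; a product carries the sum of the polarizations of its factors \\
$L_\xi$ & cup product with a divisor class $\xi$; we put $L=L_\omega$ \\
$\eta$ & the class $F_1-F_2$ on $\bP^1\times\bP^1$, where $F_1,F_2$ are fibres of the two projections and $\omega=F_1+F_2$
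\end{tabular}
\end{center}
\end{notation*}

We use the following results about weights.

\begin{theorem}[{\cite{Del74,Del80,KM74}, \cite[5.3.8 and 5.4.5]{BBD82}}]\label{thm:weights}
Over $\ol\bF_p$ the following hold.
\begin{enumerate}[\rm(a)]
\item The weak and hard Lefschetz theorems are valid, and the $\pi_i$ are algebraic.
\item If $D=\sum D_i$ is a simple normal crossing divisor on a variety $W$, the kernel of $H(W)\to H(W\setminus D)$ is the sum of the Gysin images of the $H(D_i)$.
\item For a morphism of varieties $\psi\colon W\to B$, the complex $R\psi_*\ol\bQ_\ell$ is a direct sum of shifts of simple perverse sheaves. In particular, over an open set where $\psi$ is smooth, the monodromy on the cohomology of a fibre is semisimple, and its invariants are the image of $H(W)$.
\end{enumerate}
\end{theorem}

Let $(X,\omega)$ be polarized of dimension $n$.
Put $\langle x,y\rangle=(-1)^{i(i-1)/2}\int xy$ for $x\in H^i(X)$.
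Each $L_\xi$ is skew for this pairing.
Complete $L$ and $\sum(i-n)\pi_i$ to an $\mathfrak{sl}_2$-triple by an operator $\Lambda$, and let $w=e^Le^{-\Lambda}e^L$.
If $x\in H^{n-m}(X)$ is primitive, then $w(L^jx/j!)=(-1)^jL^{m-j}x/(m-j)!$.

The \emph{Hodge form} is $(x,y)=\langle x,wy\rangle$.
It is nondegenerate, $w$-invariant, and $(-1)^i$-symmetric on $H^i(X)$.
The Lefschetz decomposition is orthogonal for it, and
\begin{equation}\label{eq:hodge}
(L^jx,L^jy)=\frac{j!}{(m-j)!}\,\langle x,L^my\rangle\qquad\text{for primitive }x,y\in H^{n-m}(X).
\end{equation}
For instance, $(\pt,\pt)=n!/\omega^n$ and $(\eta,\eta)=2$.
On a product we have $w=w\otimes w$, and hence
\begin{equation}\label{eq:mult}
(x\otimes y,x'\otimes y')=(x,x')(y,y').
\end{equation}

Since $w$ is not known to be algebraic, we enlarge the algebraic classes.
The next definition is a variant of Andr\'e's motivated cycles \cite{And96}, written with tensor fractions as in \cite{OS20}.

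\begin{definition}
A \emph{denominator} is a homogeneous algebraic class $s$ on a polarized variety such that $Ls=0$ and $(s,s)\in\bQ_{>0}$.
A class $v\in H(X)$ is \emph{fractional} if $v\otimes s$ is algebraic for some denominator $s$.
A linear map $H(X)\to H(Y)$ is \emph{fractional} if it is induced by a fractional class on $X\times Y$.
\end{definition}

By \eqref{eq:mult}, a tensor product of denominators is a denominator.
So fractional classes are stable under rational linear combinations, products, pullback, pushforward and K\"unneth projectors.
They have only components of even degree.
The fractional classes on a point form a $\bQ$-subalgebra $R\subseteq\bQ_\ell$.

\begin{lemma}\label{lem:cramer}
The operators $\Lambda$ and $w^{\pm1}$ and the projectors of the Lefschetz decomposition are fractional.
\end{lemma}
\begin{proof}
These are rational noncommutative polynomials in $L$, the $\pi_i$, and the inverses of the maps $L^m\colon H^{n-m}(X)\to H^{n+m}(X)$; see \cite[\S1.4]{Kle68}.
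We treat the inverses by Cramer's rule.

Let $e_1,\dots,e_b$ be a homogeneous basis of $U=\bigoplus_{i\ge n}H^i(X)$, and let $e_1^\vee,\dots,e_b^\vee$ be the Poincar\'e dual basis of $\bigoplus_{i\le n}H^i(X)$.
By Theorem~\ref{thm:weights}(a), the tensor $\sum e_i^\vee\otimes e_i$ is algebraic.
So is the nondegenerate tensor $u=\sum u_{ij}\,e_i\otimes e_j$ that represents $\bigoplus_mL^m$.
Permutations of tensor factors without Koszul signs are algebraic too, since they differ from the geometric ones by a sign on each K\"unneth component.

View exterior powers as spaces of alternating tensors, and multiply in $\bigwedge U\otimes\bigwedge U$.
The class
\[
s=u^b=b!\det(u_{ij})\,(e_1\wedge\dots\wedge e_b)^{\otimes2}\in H(X^{2b})
\]
is algebraic and homogeneous.
It is killed by $L$, because $L$ is a nilpotent endomorphism of $U$.
By \eqref{eq:mult}, $(s,s)$ is a positive rational multiple of the square of $\det(u_{ij})\det((e_i,e_j))$.
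Up to sign, this product is the determinant of the endomorphism of $U$ given by $L^mw$ on $H^{n+m}(X)$.
That endomorphism is a nonzero rational scalar on each Lefschetz component.
Hence $s$ is a denominator.

Finally, the cofactor formula gives
\[
b\sum_{i,j}e_i^\vee\otimes e_j^\vee\otimes\big((e_i\otimes e_j)\,u^{b-1}\big)=\Big(\sum_{i,j}(u^{-1})_{ji}\,e_i^\vee\otimes e_j^\vee\Big)\otimes s .
\]
The left side is algebraic.
The K\"unneth components of the first factor on the right represent the maps $\pm(L^m)^{-1}$.
\end{proof}

Let $X$ and $Y$ be polarized.
For a fractional map $a\colon H(X)\to H(Y)$, define $a^\dagger$ by $(ax,y)=(x,a^\dagger y)$.
This map is again fractional, and $a^{\dagger\dagger}=a$.
To $x\otimes y\in H(X\times Y)$ attach the map $(x,\cdot)\,y$.
By Lemma~\ref{lem:cramer}, this rule matches fractional classes $u$ with fractional maps $a_u$.
A check on pure tensors of even degree, using \eqref{eq:mult}, shows that
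\begin{equation}\label{eq:trace}
\Tr(a_u^\dagger a_{u'})=(u,u')\in R .
\end{equation}

\section{Positivity of the Hodge form}

Let $S\subseteq R$ be the set of finite sums of numbers $(v,v)$, where $v$ runs over the fractional classes on all polarized varieties.
It contains the squares of $R$, and it is closed under sums and products.

\begin{theorem}\label{thm:pos}
There is a ring homomorphism $\varphi\colon R\to\bR$ that is nonnegative on $S$.
\end{theorem}

The main point is that $-1\notin S$.
We first draw two consequences of the decomposition theorem.

\begin{lemma}\label{lem:kernel}
Let $T$ be a variety with a morphism to $\bP^r$, and let $G\subset T$ be the preimage of a hyperplane.
Assume that $G$ is a smooth divisor.
If $x\in H(T)$ and $x\cdot G=0$, then $x|_G=0$.
\end{lemma}
\begin{proof}
The incidence variety in $T\times\check\bP^r$ is a projective bundle over $T$, and it is smooth over a neighbourhood of the given hyperplane.
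Its cohomology has the same image in $H(G)$ as $H(T)$.
By Theorem~\ref{thm:weights}(c), this image is the space of invariants of a semisimple representation that preserves the Poincar\'e pairing.
So the pairing is nondegenerate on it.
The class $x|_G$ lies in the image and is orthogonal to it.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $W$ be a variety of even dimension $d$.
Let $D=\sum D_i$ and $G$ be linearly equivalent nonzero effective divisors such that $G$ is smooth and $D+G$ is reduced with simple normal crossings.
Let $y_i\in H^{d-2}(D_i)$ and put $v=\sum\gamma_iy_i$, where $\gamma_i$ is the Gysin map.
Assume that
\begin{enumerate}[\rm(i)]
\item $v|_{D_i}=y_i\cdot G$ for all $i$;
\item $y_i$ and $y_j$ agree on $D_i\cap D_j\cap G$ for all $i,j$.
\end{enumerate}
Then $\int uv=0$ for every $u\in H^d(W)$ with $u|_G=0$.
\end{lemma}
\begin{proof}
We use induction on the number of components of $D$ that meet $G$.

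Suppose there are none.
Then $D$ and $G$ are the fibres over $0$ and $\infty$ of a morphism $\psi\colon W\to\bP^1$, and $v|_{D_i}=0$ for all $i$.
Extend scalars to $\ol\bQ_\ell$.
The complex $R\psi_*\ol\bQ_\ell$ is a sum of shifts of skyscraper sheaves and of sheaves $j_*\mathcal L$, with $\mathcal L$ lisse on a dense open set.
Let $u'$ be the component of $u$ in the summands supported at $0$.
Then $(u-u')|_D$ is the germ at $0$ of a global section of a sum of sheaves $j_*\mathcal L$.
This section vanishes at $\infty$, hence everywhere, so $u|_D=u'|_D$.
As $u'$ vanishes on $W\setminus D$, Theorem~\ref{thm:weights}(b) gives $u'=\sum\gamma_ic_i$.
Therefore
\[
\int uv=\sum_i\int_{D_i}u\,y_i=\int u'v=\sum_i\int_{D_i}c_i\,v=0 .
\]

Now suppose that $D_1$ meets $G$.
Let $\varepsilon\colon W'\to W$ be the blow-up of $D_1\cap G$, with exceptional divisor $F$.
The strict transforms are
\[
D_1'=\varepsilon^*D_1-F,\qquad G'=\varepsilon^*G-F,\qquad D_i'=\varepsilon^*D_i\quad(i\ne1).
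\]
They satisfy the geometric hypotheses, and $D_1'\cap G'=\emptyset$.
Let $y_i'$ be the pullback of $y_i$ to $D_i'$.
Then (ii) persists, and
\[
v'\coloneqq\sum\gamma_i'y_i'=\varepsilon^*v-\gamma_F(y_1|_F).
\]
By (ii), the pullbacks of $y_1$ and $y_i$ agree on $F\cap D_i'$.
Hence $v'|_{D_i'}=y_i'\cdot(\varepsilon^*G-F)=y_i'\cdot G'$, which is (i).
By induction, $\int uv=\int\varepsilon^*u\cdot v'=0$.
\end{proof}

The next lemma uses Kleiman's smoothing of cycles \cite{Kle69} and a singular hypersurface through the cycle, as in Thomas \cite{Tho05}.
A wrong sign is then amplified on a high power of the variety, in the spirit of \cite{Del74}.

\begin{lemma}\label{lem:sign}
Let $(X,\omega)$ be polarized of dimension $2k\ge4$.
Let $v$ be the primitive part of an algebraic class $z\in H^{2k}(X)$, and put $x=(v,v)=(-1)^k\int v^2$.
Then:
\begin{enumerate}[\rm(1)]
\item $C-x\in S$ for some $C\in\bQ$;
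\item $x$ is not a negative rational number.
\end{enumerate}
\end{lemma}
\begin{proof}
We may multiply $\omega$ and $z$ by positive integers, change the sign of $z$, and add rational multiples of $\omega^k$ to $z$.
Assume that $\omega$ is the class of a very ample line bundle $\cO(1)$.

\smallskip\noindent\emph{Step 1: we may assume that $z=[Z]$ with $Z$ smooth and connected.}
A positive multiple of $z$ is the Chern character of an element of $K_0(X)$.
Every vector bundle is a quotient of a sum of bundles $\cO(t)$.
So, after scaling $z$, there is a vector bundle $\cE$ of rank $e\ge k$ with $\ch\cE\in z+\bQ[\omega]$.
Every twist of $\cE$ satisfies $c_k\in\pm(k-1)!\,z+\bQ\,\omega^k$.
Twist so that $\cE$ is ample and its sections generate $1$-jets.

A dimension count on jets shows that a general map $\cO^{e-k+1}\to\cE$ is transverse to the rank strata.
The stratum of corank two has codimension $2k+2>\dim X$.
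Hence the degeneracy locus $Z$ is smooth of codimension $k$, with class $c_k(\cE)$.
It is isomorphic to the zero locus of a section of the ample bundle $\cE\boxtimes\cO(1)$ on $T=X\times\bP^{e-k}$.
As in the proof of \cite[Theorem~7.1.1]{Laz04}, the complement of the associated divisor in $\bP(\cE\boxtimes\cO(1))$ is affine and is an $\mathbf A^{e-1}$-bundle over $T\setminus Z$.
Artin vanishing and duality give $H^j_c(T\setminus Z)=0$ for $j\le k$.
So $Z$ is nonempty and connected.

\smallskip\noindent\emph{Step 2: proof of \textup{(1)}.}
Let $\varepsilon\colon\widehat X\to X$ be the blow-up of $Z$, let $j\colon E\to\widehat X$ be the exceptional divisor, and let $\cN$ be the normal bundle of $Z$.
We omit pullbacks from the notation.
Replace $\omega$ by a large multiple, so that $\omega-E$ is very ample, $\mathcal I_Z(1)$ is globally generated, and the integer $\mu=\int_Zc_k(\cN^\vee(1))$ is positive.
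Write $[Z]=v+\omega u$; the class $u$ is fractional.

Let $Y\in|\omega-E|$ be general.
It is smooth and transverse to $E$.
The equation of $\varepsilon(Y)$ induces a section of $\cN^\vee(1)$ with a finite zero set $\Sigma$, and $\varepsilon(Y)$ is smooth outside $\Sigma$.
Cutting $Z\subset\varepsilon(Y)$ by a general hyperplane gives smooth varieties $Z'\subset B$ with $\dim B=2k-2$.

The fractional class $v'=[Z']-u|_B$ has pushforward $\omega v=0$ to $X$.
So $\int_Bv'u=0$, and $\omega v'=0$ by weak Lefschetz.
Thus
\[
\int_Bv'^2=[Z']^2-\int_Z\omega u=[Z']^2-[Z]^2+\int v^2 .
\]
It follows that $(v',v')+x$ is an integer, which proves (1).

\smallskip\noindent\emph{Step 3: classes on $Y$ and $E$.}
Assume from now on that $x\in\bQ_{<0}$, and put
\[
\kappa=\frac{x}{x-\mu}\in\bQ_{>0}.
\]
The blow-up formula gives $[Z]=j_*\sum_{i<k}c_i(\cN)(-E)^{k-1-i}$ on $\widehat X$.
Modulo $Y\cdot H(\widehat X)$ we may interchange multiplication by $E$ and by $\omega$.
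So there is $a\in H^{2k-2}(\widehat X)$ such that
\[
v=Ya+j_*b,\qquad b=\sum_{i<k}c_i(\cN)(-\omega)^{k-1-i}-u|_Z\in H^{2k-2}(Z).
\]
Since $\int_Z\omega u=\int_Zc_k(\cN)-\int v^2$, we find
\[
\int_Z\omega b=\int v^2-\int_Z\sum_{i\le k}c_i(\cN)(-\omega)^{k-i}=(-1)^k(x-\mu).
\]
Also $\int_Zv=(-1)^kx$.
As $Z$ is connected, $v|_Z=\kappa\,\omega b$.

Put $D_1=E$, $D_2=Y$, $y_1=\kappa b$ and $y_2=\kappa a|_Y$.
We claim that
\begin{equation}\label{eq:eigen}
\omega v=0,\qquad\sum\gamma_iy_i=\kappa v,\qquad v|_{D_i}=\omega y_i .
\end{equation}
Only the last equality for $i=2$ remains to be checked.
We have
\[
\gamma_2(\omega y_2-v|_Y)=\omega(\kappa v-\gamma_1y_1)-Yv=-Ev-Yv=0,
\]
and $\gamma_2$ is injective on $H^{2k}(Y)$ by weak Lefschetz.

\smallskip\noindent\emph{Step 4: proof of \textup{(2)}.}
The relations \eqref{eq:eigen} also hold on $\bP^1\times\bP^1$, with $v=\eta$, $D_i=F_i$, $(y_1,y_2)=(-1,1)$ and constant $-1$ in place of $\kappa$.
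Moreover, they pass to products, and the constants add.
Indeed, take the tensor product of the classes $v$ and the sum of the pulled back divisors.
On a component coming from one factor, take the tensor product of its $y_i$ with the classes $v$ of the other factors.
The third relation survives because each of those classes is killed by its own $\omega$.

Choose integers $r\ge1$ and $r'\ge0$ with $r\kappa-r'=1$.
On $W=\widehat X^r\times(\bP^1\times\bP^1)^{r'}$ we obtain a simple normal crossing divisor $D\in|\omega|$ and a solution of \eqref{eq:eigen} with constant $1$, for the class $v_W=v^{\otimes r}\otimes\eta^{\otimes r'}$.

Let $G\in|\omega|$ be the preimage of a general hyperplane section of $X^r\times(\bP^1\times\bP^1)^{r'}$.
We check that $G$ is transverse to all strata of $D$, including the open one.
Refine the stratification of $\widehat X$ defined by $E+Y$ by separating $\varepsilon^{-1}(\Sigma)$ from the rest of $E\cap Y$.
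Each piece then maps smoothly onto a smooth locally closed subset of $X$.
The same is true for products of pieces, so Bertini's theorem for their images gives the transversality.

Now $\omega v_W=0$, and $\omega(y_i-y_j)=0$ on $D_i\cap D_j$.
Lemma~\ref{lem:kernel} gives $v_W|_G=0$ and hypothesis (ii) of Lemma~\ref{lem:pencil}, while \eqref{eq:eigen} gives hypothesis (i).
Hence $\int v_W^2=0$.
But $\int v_W^2=\pm2^{r'}x^r\ne0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:single}
Every element of $S$ is a positive rational multiple of a number $x$ as in Lemma~\ref{lem:sign}.
\end{lemma}
\begin{proof}
Let $S_k$ be the set of quotients $(v,v)/(\pt,\pt)$, where $v\in H^{2\dim V-2k}(V)$ is a fractional class with $Lv=0$ on some polarized $V$.
Let $k\ge1$, and let $v_1,v_2$ be two such classes.
Then $v_1\otimes\pt+\pt\otimes v_2$ is another one, and its two terms are orthogonal.
So $S_k$ is closed under addition.
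It is also closed under multiplication by rational squares, hence by all positive rationals.
Tensoring with $\eta$ gives $2S_k\subseteq S_{k+1}$, so $S_k\subseteq S_{k+1}$ for all $k\ge0$.
By Lemma~\ref{lem:cramer} and \eqref{eq:hodge}, we conclude that $S=\bigcup_{k\ge2}S_k$.

Tensor the class that represents a given element of $S$ with a suitable denominator.
We are reduced to $(z,z)$, where $z\in H^{2\dim V-2k}(V)$ is algebraic, $Lz=0$ and $k\ge2$.
The case $z=0$ is trivial.
Otherwise $m=\dim V-2k\ge0$ and $z=L^my$ with $y$ primitive.
Let $h$ be the hyperplane class of $\bP^m$.
The algebraic class $z\otimes1$ has middle degree on $V\times\bP^m$.
Its primitive part is
\[
v=\frac1{m+1}\sum_{j=0}^m(-1)^jL^{m-j}y\otimes h^j ,
\]
because $v$ is killed by $\omega+h$ and is congruent to $z\otimes1$ modulo $\omega+h$.
By \eqref{eq:hodge}, $(v,v)=(z,z)/(m+1)!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
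By Lemmas~\ref{lem:sign} and~\ref{lem:single}, the preordering $S$ does not contain $-1$.
It therefore lies in a prime cone \cite[\S4.3]{BCR98}.
This means that there is a homomorphism from $R$ to an ordered field which is nonnegative on $S$.
By the same lemmas, for each $t\in R$ there is $C\in\bQ$ with $C-t^2\in S$.
So every element of the image is bounded by an integer.
Composing with the standard part map gives $\varphi$.
\end{proof}

\section{Proof of Theorem \ref{thm:parity}}

Put $\tau=\varphi\circ\Tr$.
For polarized $X$ and $Y$, let $\cF(X,Y)$ be the $\bQ$-vector space of fractional maps $H(X)\to H(Y)$.
By \eqref{eq:trace} and Theorem~\ref{thm:pos}, the form $\tau(a^\dagger b)$ on $\cF(X,Y)\otimes_\bQ\bR$ is positive semidefinite.
It has finite rank, since all sufficiently large Gram determinants vanish already in $R$.
Let $\cA(X,Y)$ be the quotient by its kernel.
The kernel consists of the $b$ with $\tau(cb)=0$ for all $c\in\cF(Y,X)$.
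So it does not depend on the polarizations, and composition and $\dagger$ descend to the quotients.
The image of $\cF(X,Y)$ in $\cA(X,Y)$ is dense.

Fix a polarized variety $X$ of dimension $n$ and write $\cA=\cA(X,X)$.

\begin{proposition}\label{prop:hilbert}
The algebra $\cA$ acts on a finite-dimensional complex Hilbert space $\cH$ in such a way that $a^\dagger$ is the adjoint of $a$ and the trace of $a$ is $\tau(a)$.
\end{proposition}
\begin{proof}
Since $\tau(a^\dagger a)>0$ for $a\ne0$, the complexification $\cA_\bC$, with the antilinear extension of $\dagger$, is a finite-dimensional $C^*$-algebra.
It is thus a product of matrix algebras, and $\tau=\sum m_s\Tr_s$, where $m_s$ is the value of $\tau$ on a minimal idempotent of the $s$-th factor.
Let $b=\dim H(X)$.
The identity $\Tr(\bigwedge^{b+1}a)=0$ is a polynomial relation among the $\Tr(a^j)$.
By Zariski density, the $\tau(a^j)$ satisfy it for all $a\in\cA_\bC$.
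For a minimal idempotent it reads $\binom{m_s}{b+1}=0$, so $m_s$ is a nonnegative integer.
Let $\cH$ be the sum of the standard representations with multiplicities $m_s$.
\end{proof}

Put $\cH^i=\pi_i\cH$, and let $a\in\cF(X,X)$ preserve degrees.
By Newton's identities,
\begin{equation}\label{eq:charpoly}
\det(t-a\mid\cH^i)=\varphi\big(\det(t-a\mid H^i(X))\big).
\end{equation}
In particular, a correspondence has the same characteristic polynomial on $\cH^i$ as on $H^i(X)$.

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Let $a\in\pi_i\cF(X,X)\pi_i$ satisfy $a^\dagger=a$.
As $i$ is odd, the form $(x,(t-a)y)$ on $H^i(X)$ is alternating.
Taking Pfaffians, we see that $\det(t-a\mid H^i(X))$ is the square of a monic polynomial.
That polynomial has coefficients in $R$, because $R$ is a $\bQ$-algebra.
Squares of monic real polynomials of a given degree form a closed set.
By \eqref{eq:charpoly} and density, every self-adjoint element of $\pi_i\cA\pi_i$ therefore has even-dimensional eigenspaces on $\cH^i$.

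Let $\alpha$ be a real root of $P_i(\Gamma,t)$, and put $a=(\Gamma^*-\alpha)^m\pi_i\in\cA$ with $m=\dim\cH^i$.
The multiplicity of $\alpha$ is the dimension of the kernel of $a$ on $\cH^i$.
This is also the kernel of $a^\dagger a$, so its dimension is even.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

We consider finite-dimensional graded real vector spaces $M=\bigoplus_{j\in\bZ}M_j$ with a nondegenerate bilinear form $Q$.
We require that $Q$ pair $M_j$ only with $M_{-j}$, and that $Q(x,y)=(-1)^jQ(y,x)$ for $x\in M_j$.
A skew operator $L$ of degree $2$ \emph{polarizes} $M$ if, for all $m\ge0$, the map $L^m\colon M_{-m}\to M_m$ is bijective and $Q(x,L^mx)>0$ for every nonzero $x\in M_{-m}\cap\ker L^{m+1}$.

Grade $\cH$ by $\cH_j=\cH^{n+j}$, and let $Q(x,y)$ be the real part of the inner product of $x$ and $w^{-1}y$.
The identities
\[
w^\dagger=w^{-1},\qquad w^2=\sum(-1)^{i-n}\pi_i,\qquad L_\xi^\dagger w^{-1}=-w^{-1}L_\xi
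\]
hold in $\cF(X,X)$.
So $Q$ has the required symmetry, and $L_\xi$ is skew for all $\xi\in\N^1(X)_\bR$.

\begin{lemma}\label{lem:real}
For every real ample class $\xi$ on $X$, the operator $L_\xi$ polarizes $\cH$.
\end{lemma}
\begin{proof}
We use the inductive argument of McMullen \cite{McM93}.
For a polarized variety $Y$, grade $M(Y)=\cA(X,Y)$ by the projectors $\pi_{\dim Y+j}$, and put $Q(a,b)=\tau(a^\dagger w^{-1}b)$.
Here $a^\dagger w^{-1}$ is the adjoint of $a$ for the Hodge form on $X$ and the pairing $\langle\,,\rangle$ on $Y$.
Thus $Q$ does not depend on the polarization of $Y$.
If $a\in M(Y)_{-m}$ is primitive, then $Q(a,L^ma)=m!\,\tau(a^\dagger a)$.
So every rational ample class polarizes $M(Y)$.

We show by induction on $\dim Y$ that every real ample class $\xi$ does too.
This is clear if $\dim Y\le1$.
Otherwise write $\xi=\sum t_s[Y_s]$ with $t_s>0$ and $Y_s$ smooth and very ample.
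Suppose that $m\ge1$, $a\in M(Y)_{-m}$ and $L_\xi^ma=0$.
The restrictions $a_s\in M(Y_s)_{-(m-1)}$ are primitive, and
\[
0=Q(a,L_\xi^ma)=\sum_st_s\,Q(a_s,L_\xi^{m-1}a_s).
\]
By induction all $a_s$ vanish.
Hence $L_{[Y_s]}a=0$, and so $a=0$.
This proves bijectivity on the whole ample cone.
The forms on the primitive subspaces are then nondegenerate and vary continuously, so they are positive definite.

Finally, $\cH$ is a direct summand of a free module over $\cA=M(X)$.
So the bijectivity holds on $\cH$.
Positivity on $\cH$ holds for $\xi=\omega$ by the definition of $Q$, and for the other ample classes by continuity.
\end{proof}

Next we recall what we need about nilpotent orbits.
Let $M$ be a real vector space with a nondegenerate $(-1)^k$-symmetric form $Q$.
Let $\cD$ be the set of filtrations of $M_\bC$ that define a Hodge structure of weight $k$ polarized by $Q$.
For a nilpotent operator $\theta$, let $\Gr_a$ be the graded pieces of its monodromy filtration centred at $0$.
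For $a\ge0$ put $P_a=\ker(\theta^{a+1}\colon\Gr_a\to\Gr_{-a-2})$.

\begin{theorem}[{\cite[(6.16) and (3.17)]{Sch73}; see also \cite[\S3]{CKS86}}]\label{thm:schmid}
Let $\theta$ be real, nilpotent and skew, and let $F$ be a filtration with $\theta F^p\subseteq F^{p-1}$.
\begin{enumerate}[\rm(a)]
\item If $e^{\ii y\theta}F\in\cD$ for all $y\gg0$, then $F$ induces a Hodge structure of weight $k+a$ on each $\Gr_a$, and $Q_a=Q(\cdot,\theta^a\cdot)$ polarizes the Hodge substructure $P_a$.
\item If $e^{z\theta}F\in\cD$ for all $z\in\bC$, then $e^{z\theta}F$ is independent of $z$.
\end{enumerate}
\end{theorem}

Part (b) holds because horizontal holomorphic maps from a disc decrease distances.
The following consequence belongs to the theory of \cite{CKS86}; see \cite{AHL25} for an algebraic treatment of such results.

\begin{lemma}\label{lem:descent}
Let $L$ and $\theta$ be commuting skew operators of degree $2$ on a graded space $(M,Q)$.
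\begin{enumerate}[\rm(1)]
\item If $L+y\theta$ polarizes $M$ for all $y\ge0$, then $L$ polarizes each $(P_a,Q_a)$, where the part of $P_a$ coming from $M_{j-a}$ is placed in degree $j$.
\item If $L+y\theta$ polarizes $M$ for all $y\in\bR$, then $\theta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that all degrees of $M$ have the parity of one integer $k$.
Put $F^p=\bigoplus_{j\le k-2p}M_j\otimes\bC$.

We first note that a skew operator $L'$ of degree $2$ polarizes $M$ if and only if $e^{\ii L'}F\in\cD$.
The direct implication is \cite[Lemma~3.12]{CKS86}.
Conversely, if $e^{\ii L'}F\in\cD$, then conjugating by the grading gives $e^{\ii yL'}F\in\cD$ for all $y>0$.
So Theorem~\ref{thm:schmid}(a) applies to $L'$.
Since $F=\ol F$, the Hodge structure on $\Gr_a$ is of type $(p,p)$ with $2p=k+a$.
The monodromy filtration consists of graded subspaces, so $\Gr_a$ is concentrated in degree $-a$.
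Hence $L'^a\colon M_{-a}\to M_a$ is bijective, and the positivity is the polarization statement.

For (1), apply Theorem~\ref{thm:schmid}(a) to $\theta$ and $e^{\ii L}F$.
It shows that $e^{\ii L}F$ induces a polarized Hodge structure of weight $k+a$ on $P_a$.
The filtration induced by $F$ is the one attached to the shifted grading and the weight $k+a$.
So $L$ polarizes $P_a$ by the criterion above.

For (2), we have $e^{z\theta}e^{\ii L}F\in\cD$ for all $z\in\bC$, because real isometries preserve $\cD$.
By Theorem~\ref{thm:schmid}(b), $\theta$ preserves $e^{\ii L}F$, and hence $F$.
An operator of degree $2$ that preserves $F$ is zero.
\end{proof}

\begin{proposition}\label{prop:boxes}
Let $V$ be a finite-dimensional real vector space, $\cC\subseteq V$ a nonempty open convex cone, and $\sigma$ a linear automorphism with $\sigma\cC=\cC$.
Let $M$ be a graded complex vector space with a real form $Q$ as above.
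Suppose given the following complex linear operators on $M$:
\begin{itemize}
\item commuting skew operators $L_\xi$ of degree $2$, linear in $\xi\in V$, which polarize $M$ for $\xi\in\cC$;
\item a graded isometry $g$ with $gL_\xi g^{-1}=L_{\sigma\xi}$.
\end{itemize}
Then the multiset of pairs $(j,|\alpha|^2)$, where $\alpha$ is an eigenvalue of $g$ on $M_j$, is a disjoint union of boxes $B(\nu,a)$.
For each box there are generalized eigenvectors $\theta_j\in V$ of $\sigma$, with eigenvalues $\nu_j$, such that $\prod_jL_{\theta_j}^{a_j}\ne0$.
\end{proposition}
\begin{proof}
We use induction on $\dim V$.
Generalized eigenvectors lift from quotients, so we may replace $V$ and $\cC$ by their images and assume that $\xi\mapsto L_\xi$ is injective.

If $V=0$, the zero operator polarizes $M$.
Then $M=M_0$ and $Q$ is positive definite.
So every pair is $(0,1)$, which is a box of length zero.

Let $V\ne0$.
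By Lemma~\ref{lem:descent}(2), the closed cone $\ol\cC$ contains no line.
The Perron--Frobenius theorem for cones \cite{Bir67} gives a nonzero $\theta\in\ol\cC$ and $\nu_0>0$ with $\sigma\theta=\nu_0\theta$.
Form the spaces $P_a$ for $L_\theta$.
Both $g$ and the $L_\xi$ act on them, and $L_\theta$ acts as zero.
By Lemma~\ref{lem:descent}(1), every $\xi\in\cC$ polarizes $P_a$.
Since $gL_\theta=\nu_0L_\theta g$, the operator $g_a=\nu_0^{a/2}g$ is an isometry for $Q_a$.
So the induction hypothesis applies to $(P_a,Q_a,g_a)$ and $V/\bR\theta$.

The graded space of the monodromy filtration is $\bigoplus_a\bigoplus_{e=0}^aL_\theta^eP_a$.
An eigenvalue $\beta$ of $g_a$ in degree $j$ thus gives, for $0\le e\le a$, the eigenvalue $\nu_0^{e-a/2}\beta$ of $g$ in degree $j-a+2e$.
The resulting pairs are
\[
\big(j+m,\ \nu_0^m|\beta|^2\big),\qquad m=-a,-a+2,\dots,a .
\]
Hence a box $B(\nu',a')$ of $P_a$ yields the box $B((\nu_0,\nu'),(a,a'))$ of $M$, and these boxes exhaust the eigenvalues.
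Finally, $L_\theta^a$ is injective on $\Gr_a$.
So if a product of operators $L_\xi$ is nonzero on $P_a$, its product with $L_\theta^a$ is nonzero on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $\bk$ is again arbitrary.
Let $X_0$ be a specialization as in \S\ref{sec:prelim}, and let $\cH$ be its Hilbert space.
Put $V=\N^1(X)_\bR$ and $\sigma=f^*$.
Let $\cC$ be the preimage of the ample cone of $X_0$ under \eqref{eq:spec}.
Surjective self-morphisms are finite, so $\sigma\cC=\cC$.

The relation $\langle f^*x,f^*y\rangle=\deg f\,\langle x,y\rangle$ reads $(f^*)^\dagger w^{-1}f^*=\deg f\cdot w^{-1}$.
Hence $g=f^*/\sqrt{\deg f}$ is an isometry of $(\cH,Q)$.
By Lemma~\ref{lem:real}, Proposition~\ref{prop:boxes} applies.
Together with \eqref{eq:charpoly}, it splits $\Sp(f)$ into boxes that satisfy (1).

A box $B(\nu,a)$ contains a point with first coordinate $-|a|$.
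As $H^0(X)$ is a line on which $f^*$ is the identity, all lengths are at most $n$, and exactly one equals $n$.
For this longest box, $\nu^a=\deg f$.

Let $A^k\subseteq H^{2k}(X)$ be the $\bQ$-span of the products of $k$ divisor classes.
The action on $\cH$ of products of $k$ elements of $V$ factors through $A^k\otimes_\bQ\bR$.
So for each box and each $0\le e\le a$, the product $\theta^e=\prod\theta_j^{e_j}$ is a nonzero generalized eigenvector in $A^{|e|}\otimes_\bQ\bR$, with eigenvalue $\nu^e$.
The rational polynomial $P_{2|e|}(f,t)$ annihilates $f^*$ on $A^{|e|}$.
Thus $\nu^e$ is an eigenvalue on $H^{2|e|}(X)$, and by Poincar\'e duality
\begin{equation}\label{eq:bounds}
\nu^e\le\chi_{2|e|},\qquad \deg f/\nu^e\le\chi_{2n-2|e|}.
\end{equation}

For the longest box, the intersection number $\theta^a$ is nonzero, so each $\theta^e$ is numerically nontrivial.
Let $\lambda_k'$ be the product of the $k$ largest $\nu_j$ of this box, each repeated $a_j$ times.
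The sequence $\lambda_k'$ is log-concave, and
\[
\lambda_k'\le\lambda_k\le\chi_{2k}.
\]
The second inequality holds because $P_{2k}(f,t)$ annihilates $f^*$ on $\N^k(X)_\bR$.

It remains to show that $\chi_{2k}\le\lambda_k'$.
Let an eigenvalue $\alpha$ on $H^i(X)$ have index $m$ in a box $B(\nu,a)$.
Write $m=m^+-m^-$ in terms of its positive and negative parts, and put $k_1=|m^+|$ and $k_2=n-|m^-|$.
Then
\begin{equation}\label{eq:split}
k_1+k_2=i,\qquad k_2-k_1\ge n-|a|\ge0,\qquad|\alpha|^2=\nu^{m^+}\cdot\frac{\deg f}{\nu^{m^-}}\le\chi_{2k_1}\chi_{2k_2}.
\end{equation}
If $k_1=k_2$, then the box is the longest one and $m_j=\pm a_j$ for all $j$.
In that case $|\alpha|=\nu^{m^+}\le\lambda'_{k_1}$.

Let $\rho$ be the maximum of the ratios $\chi_{2k}/\lambda_k'$, and let $k$ be the least index that attains it.
Take $\alpha$ on $H^{2k}(X)$ with $|\alpha|=\chi_{2k}$.
If $k_1<k_2$, then $k_1<k$, and \eqref{eq:split} gives
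\[
\chi_{2k}^2<\rho^2\lambda'_{k_1}\lambda'_{k_2}\le(\rho\lambda_k')^2=\chi_{2k}^2,
\]
which is absurd.
So $k_1=k_2$ and $\rho\le1$.
Therefore $\lambda_k'=\lambda_k=\chi_{2k}$ for all $k$.
This proves (2), and \eqref{eq:bounds} becomes (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We have just seen that $\chi_{2k}=\lambda_k$ and that this sequence is log-concave.
So (1) follows from \eqref{eq:split}.

For (2), suppose that two eigenvalues $\alpha,\alpha'$ on $H^{2k}(X)$, counted with multiplicity, have absolute value greater than $\sqrt{\lambda_{k-1}\lambda_{k+1}}$.
By \eqref{eq:split} and log-concavity, both have $k_1=k_2=k$.
So they lie in the longest box, and $|\alpha|=\nu^e$, $|\alpha'|=\nu^{e'}$ with $e\ne e'$ and $|e|=|e'|=k$.
The coordinatewise minimum and maximum of $e$ and $e'$ have sums $k-s$ and $k+s$ for some $s\ge1$.
By Theorem~\ref{thm:main}(3),
\[
|\alpha\alpha'|=\nu^{\min(e,e')}\,\nu^{\max(e,e')}\le\lambda_{k-s}\lambda_{k+s}\le\lambda_{k-1}\lambda_{k+1},
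\]
a contradiction.
\end{proof}

\end{document}
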